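\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[UKenglish]{babel}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sk}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A dichotomy of dimensions via closed geodesics on typical convex surfaces.}
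\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimensions $n$ in which the boundary of a typical convex body in $\R^{n+1}$ carries a closed geodesic: they are precisely the odd ones. For even $n$ this extends the theorem proved by Gruber in 1991 for $n=2$. For odd $n\ge3$ that theorem fails to an extreme degree: a typical convex surface has continuum many simple closed geodesics, and their lengths are unbounded.
\end{abstract}

\section{Introduction}

By classical theorems of Birkhoff~\cite{birkhoff} and of Lyusternik and Fet~\cite{LF}, the boundary of every smooth convex body in $\R^{n+1}$ carries a closed geodesic. Geodesics, understood as locally shortest curves, make sense on all convex surfaces, but on a typical one, in the sense of Baire category, they behave quite differently. Such a surface is $C^1$ and strictly convex~\cite{klee}, and yet most of its points are not interior to any geodesic, as Zamfirescu~\cite{zam82} discovered. Gruber proved that a typical convex surface in $\R^3$ has no simple closed geodesic~\cite{gruber88}, and later that it has no closed geodesic whatsoever~\cite{gruber91}.

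Does a typical convex surface of dimension $n\ge3$ have a closed geodesic? The two-dimensional approach, through the curvatures at the vertices of a polytope, does not apply, and as far as we are aware the question has not been answered for any such $n$. There is no shortage of long geodesics. Zamfirescu~\cite{zam92} found arbitrarily long ones on typical surfaces, and Kapovitch, Lytchak and Petrunin~\cite{KLP} proved that the geodesic flow of any convex hypersurface is defined almost everywhere for all time. In dimension two, Rouyer and V\^ilcu~\cite{RV} have studied simple closed geodesics on typical Alexandrov surfaces. The closest result in higher dimensions is due to Cheng~\cite{cheng}, who constructs, for each odd $n\ge3$, a convex hypersurface with a non-degenerate closed geodesic of index zero. Synge's theorem~\cite{synge} forbids this for even $n$. Cheng's examples indicate that parity matters, but they give information only near particular bodies. Synge's theorem, for its part, concerns only smooth surfaces and geodesics of index zero.

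In this paper we answer the question in every dimension. If $n$ is even, a typical convex surface has no closed geodesic. If $n\ge3$ is odd, all surfaces in a dense open set have a simple closed geodesic, and on a typical surface the lengths of such geodesics fill a Cantor set. See Theorems~\ref{thm:odd} and~\ref{thm:even}, and Corollary~\ref{cor:dich}.

We now fix our terminology. Throughout, $n\ge2$ and $\K$ is the space of convex bodies in $\R^{n+1}$, that is, compact convex sets with non-empty interior, under the Hausdorff metric. It is a separable Baire space. A \emph{typical} body has a property if the bodies with that property form a residual set. Smooth means $C^\infty$, and an \emph{ovaloid} is a body with smooth boundary and positive definite second fundamental form. Ovaloids and polytopes are both dense in $\K$; see~\cite{schneider}. The intrinsic metric of $\partial K$ is denoted by $d_K$.

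\begin{defn}
Let $r,L>0$. A \emph{closed $r$-geodesic of length $L$} of $K\in\K$ is an $L$-periodic mapping $\gamma\colon\R\to\partial K$ such that
\[
d_K(\gamma(s),\gamma(t))=|s-t|\qquad\text{whenever }|s-t|\le r.
\]
A \emph{closed geodesic} is a closed $r$-geodesic for some $r>0$. It is \emph{prime} if $L$ is its least period, \emph{simple} if it is injective on $\R/L\Z$, and \emph{stable} if no closed curve in $\partial K$ which is uniformly close enough to it is shorter.
\end{defn}

By compactness, the closed geodesics are exactly the locally shortest closed curves of unit speed. Note that necessarily $L\ge2r$.

The game in our proof of Theorem~\ref{thm:odd}\eqref{odd:b} comes from the work of Dymond and Maleva~\cite{DM} on differentiability points of typical Lipschitz functions, which develops that of Preiss and Ti\v ser~\cite{PT}. Its central idea is that extremality turns uniform approximation into control at all scales. If a $1$-Lipschitz function has slope nearly one along a curve, then any uniformly close $1$-Lipschitz function has nearly the same slopes at most points of the curve. In a Banach--Mazur game, Player~II always replies with such an extremal function, and the resulting control makes the limit of a sequence of differentiability points a differentiability point.

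Our setting is similar, with the roles of the function and the curve exchanged. The surfaces chosen by Player~II carry a circle-valued function of maximal slope along a closed curve, and this confines the shortest closed curves of all nearby surfaces. A limit of closed geodesics need not be a geodesic, but extremality allows Player~II to keep one scale $r$ throughout the game. No theorem of~\cite{DM} is used.

Three further ideas are borrowed. Obtaining stability in a flat region from parallel transport without fixed normal vectors is the principle behind~\cite{cheng}. Proving non-existence by approximation with polytopes in general position is the strategy of~\cite{gruber88,gruber91}. The induction on length which rules out multiple covers in Section~\ref{sec:even} is familiar from Anosov's proof of the bumpy metric theorem~\cite{anosov}. Standard facts of Riemannian geometry may be found in~\cite{docarmo}.

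\section{Main Results}

\subsection{Statement of main results}

\begin{theorem}\label{thm:odd}
Let $n\ge3$ be odd and $A>0$.
\begin{enumerate}[(a)]
\item\label{odd:a} Every body in some dense open subset of $\K$ has a stable, simple closed geodesic of length greater than $A$.
\item\label{odd:b} For a typical $K\in\K$ there is a Cantor set in $(A,\infty)$, each point of which is the length of a simple closed geodesic of $K$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:even}
Let $n\ge2$ be even. Then a typical $K\in\K$ has no closed geodesic.
\end{theorem}

The geodesics excluded by Theorem~\ref{thm:even} may have self-intersections and need not be stable. The case $n=2$ is Gruber's theorem, on which our proof does not rely. Letting $A$ run through $\N$ we obtain the following dichotomy.

\begin{cor}\label{cor:dich}
Let $n\ge2$. If $n$ is even, a typical convex body in $\R^{n+1}$ has no closed geodesic. If $n$ is odd, it has continuum many simple closed geodesics longer than any given bound.
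\end{cor}

\subsection{Strategy of the proof of typical existence}

We first describe the extremal surfaces which take the place of the conical functions of~\cite{DM}.

\paragraph{Notation.} Let $N\colon\R\to\Sph^n$ be continuous, piecewise smooth and $L$-periodic. Define $U(t)\in SO(n+1)$ by
\begin{equation}\label{eq:transport}
U'=\Omega U,\qquad U(0)=I,\qquad\text{where }\ \Omega x=\sk{x}{N}N'-\sk{x}{N'}N.
\end{equation}
Then $U(t)N(0)=N(t)$. The fields $Y(t)=U(t)Y(0)$ with $Y(0)\perp N(0)$ are called \emph{parallel}; they satisfy
\begin{equation}\label{eq:parallel}
Y\perp N,\qquad Y'=-\sk{Y}{N'}N.
\end{equation}
If $N$ is the unit normal of a hypersurface along a curve, these are the parallel fields of Riemannian geometry. We call $H=U(L)$ the \emph{holonomy} of $N$ and write $\Fix H=\ker(H-I)$. We have $U(t+L)=U(t)H$, so a parallel field $Y$ is $L$-periodic exactly when $Y(0)\in\Fix H$. Parity enters the paper only through the fact that, as $H\in SO(n+1)$,
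\begin{equation}\label{eq:parity}
\dim\Fix H\equiv n+1\pmod 2.
\end{equation}

For a smooth regular curve $\gamma$, let $\gamma''_\perp$ be the component of $\gamma''$ orthogonal to $\gamma'$.

\begin{defn}\label{def:loop}
A smooth regular curve $\gamma\colon\R/L\Z\to\R^{n+1}$ is a \emph{convex loop} if
\begin{equation}\label{eq:loop}
\sk{\gamma(s)-\gamma(t)}{\gamma''_\perp(t)}>0\qquad\text{for all distinct }s,t\in\R/L\Z.
\end{equation}
Its \emph{normal} is $N=-\gamma''_\perp/|\gamma''_\perp|$, and its holonomy $H$ is that of $N$. The unit tangent of $\gamma$ is parallel, so $\Fix H\supseteq\Span\{N(0),\gamma'(0)\}$. We call $\gamma$ \emph{twisted} if equality holds. A body is \emph{flat along $\gamma$} if it has the form
\begin{equation}\label{eq:flat}
C\cap\{x\colon\sk{x-\gamma(t)}{N(t)}\le0\text{ for all }t\},
\end{equation}
where $C\in\K$ contains $\gamma$ in its interior.
\end{defn}

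These notions do not depend on the parameterisation. Convex loops are simple, and every simple closed geodesic of an ovaloid is a convex loop whose normal is the outer normal of the ovaloid. The proof of Lemma~\ref{lem:rigid} shows that~\eqref{eq:flat} always has non-empty interior.

Theorem~\ref{thm:odd} splits into two statements, proved in Sections~\ref{sec:game} and~\ref{sec:detect} respectively.

\begin{theorem}\label{thm:game}
Let $K_0\in\K$ be flat along a twisted convex loop of length greater than $A$. Then $K_0$ has an open neighbourhood $\U$ in which every body has a stable, simple closed geodesic of length greater than $A$. Moreover, for a typical $K\in\U$ the lengths of simple closed geodesics of $K$ include a Cantor set in $(A,\infty)$.
\end{theorem}

\begin{theorem}\label{thm:detect}
Let $n\ge3$ be odd and $A>0$. The bodies which are flat along a twisted convex loop of length greater than $A$ are dense in $\K$.
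\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
By Theorem~\ref{thm:detect}, the union of the sets $\U$ given by Theorem~\ref{thm:game} is dense and open. This proves~\eqref{odd:a}. Countably many of these sets have the same union, and~\eqref{odd:b} follows.
\end{proof}

\subsection{Application to the theorems of Lyusternik--Fet and Synge}

\begin{cor}
If $n$ is even, every convex body in $\R^{n+1}$ is a limit of strictly convex bodies with $C^1$ boundary and no closed geodesic. If $n\ge3$ is odd, every convex body in $\R^{n+1}$ is a limit of ovaloids with a stable, simple closed geodesic.
\end{cor}

\begin{proof}
For even $n$, combine Theorem~\ref{thm:even} with Klee's theorem~\cite{klee} that a typical body is strictly convex with $C^1$ boundary. For odd $n$, use Theorem~\ref{thm:odd}\eqref{odd:a} and the density of ovaloids.
\end{proof}

\section{Typical existence near twisted loops}\label{sec:game}

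This section is devoted to Theorem~\ref{thm:game}. We begin with some standard facts about convergence.

\begin{lemma}\label{lem:conv}
Let $K_j\to K$ in $\K$.
\begin{enumerate}[(i)]
\item\label{conv:map} There are $\lambda_j\to1$ and $\lambda_j$-Lipschitz mappings $\partial K\to\partial K_j$ which converge uniformly to the identity.
\item\label{conv:dist} If $x_j,y_j\in\partial K_j$ converge to $x,y$, then $d_{K_j}(x_j,y_j)\to d_K(x,y)$.
\item\label{conv:geo} If $\gamma_j$ is a closed $r$-geodesic of $K_j$ of length $L_j$ and $L_j\to L<\infty$, then a subsequence of $(\gamma_j)$ converges locally uniformly to a closed $r$-geodesic of $K$ of length $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $0\in\Int K$ and choose $\lambda_j\to1$ with $K_j\subseteq\lambda_jK$. The nearest point projection $\pi_j$ onto $K_j$ is $1$-Lipschitz. It maps $\lambda_j\partial K$ onto $\partial K_j$, moving points by at most the Hausdorff distance between $K_j$ and $\lambda_jK$. Thus $x\mapsto\pi_j(\lambda_jx)$ satisfies~\eqref{conv:map}.

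For~\eqref{conv:dist}, write $x_j=\pi_j(\lambda_jx_j')$ and $y_j=\pi_j(\lambda_jy_j')$ with $x_j',y_j'\in\partial K$. Then $x_j'\to x$, $y_j'\to y$ and
\[
d_{K_j}(x_j,y_j)\le\lambda_jd_K(x_j',y_j')\to d_K(x,y).
\]
The opposite bound follows from the Arzel\`a--Ascoli theorem and lower semicontinuity of length. The same theorem and~\eqref{conv:dist} give~\eqref{conv:geo}.
\end{proof}

\paragraph{Notation.} A \emph{tube} is a closed tubular $\delta$-neighbourhood $V\subseteq\R^{n+1}$ of an oriented, smooth, simple closed curve, called its \emph{core}. Let $\Lambda(K,V)$ be the set of closed Lipschitz curves in $\partial K\cap V$ which are freely homotopic in $V$ to the core, and let $\ell(K,V)$ be the infimum of their lengths. Uniformly close curves in $V$ are homotopic. Hence the lengths of members of $\Lambda(K,V)$ are bounded away from zero and, by the Arzel\`a--Ascoli theorem, the infimum is attained if $\Lambda(K,V)\ne\emptyset$ and is lower semicontinuous in $K$. A curve which attains it, parameterised by arc length, is called a \emph{minimiser}.

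\medskip
The next lemma is the extremality on which everything in this section rests.

\begin{lemma}\label{lem:rigid}
Let $K$ be flat along a twisted convex loop $\gamma$ of unit speed and length $L$. Then $\partial K$ is smooth near $\gamma$, and $\gamma$ is a closed geodesic of $K$. For every sufficiently thin tube $V$ with core $\gamma$ we have $\ell(K,V)=L$, and the only minimisers are the curves $\gamma(\cdot+t_0)$.
\end{lemma}

\begin{proof}
Put $\kappa=|\gamma''|=\sk{\gamma'}{N'}>0$. The hyperplanes $\gamma(t)+N'(t)^\perp$ are transversal to $\gamma$. So each point $x$ near $\gamma$ can be written, uniquely and smoothly, as
\[
x=\gamma(t)+\xi+hN(t),\qquad\xi\perp N(t),N'(t),
\]
with $\xi$ and $h$ small. Consider $g_x(s)=\sk{x-\gamma(s)}{N(s)}$. We have $g_x(t)=h$ and $g_x'(t)=0$. By~\eqref{eq:loop}, the function $g_{\gamma(t)}$ has a strict global maximum at $t$, where its second derivative is $-\kappa(t)$. By compactness, if $x$ is close enough to $\gamma$, then $g_x$ is strictly concave on an interval around $t$ and attains its global maximum in that interval. Hence $\max g_x=h$. Near $\gamma$, therefore, $K$ is given by $h\le0$ and $\partial K$ by $h=0$. Since $\gamma''$ is normal to this smooth hypersurface, $\gamma$ is a closed geodesic.

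Let $V$ lie in the neighbourhood just described, and let $\alpha\in\Lambda(K,V)$ have unit speed and length $l$. Write $\alpha(u)=\gamma(t(u))+\xi(u)$, where $t\colon\R\to\R$ is Lipschitz and $t(u+l)=t(u)+L$. With $e=\gamma'(0)$, set
\[
D(u)=t(u)e+U(t(u))^{-1}\xi(u).
\]
We have $U(t)e=\gamma'(t)$ and, by~\eqref{eq:transport}, $\Omega\xi=0$. Therefore $D'=U^{-1}\alpha'$ almost everywhere, and $D$ is $1$-Lipschitz. The coordinate $\sk{D}{e}$ is the function of maximal slope mentioned in the Introduction. Fix $u$ and put $w=U(t(u))^{-1}\xi(u)$. Then
\[
D(u+l)-D(u)=Le+(H^{-1}-I)w,
\]
and the two summands are orthogonal because $He=e$. Consequently
\begin{equation}\label{eq:slope}
l^2\ge L^2+|(H^{-1}-I)w|^2.
\end{equation}
Thus $l\ge L$. If $l=L$, then $w\in\Fix H$, so twistedness gives $\xi(u)\in\Span\{N,\gamma'\}$. As $\xi(u)\perp N,N'$ and $\sk{\gamma'}{N'}>0$, we get $\xi(u)=0$. This holds for all $u$, so $\alpha=\gamma\circ t$, where $|t'|=1$ almost everywhere and $t(u+L)=t(u)+L$. Hence $t(u)=u+t_0$.
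\end{proof}

\begin{defn}
Let $\U\subseteq\K$ be non-empty and open and let $V$ be a tube. We call $(\U,V)$ an \emph{$r$-trap} if, for every $K\in\U$, the set $\Lambda(K,V)$ is non-empty and each of its minimisers is a simple closed $r$-geodesic contained in $\Int V$.
\end{defn}

\begin{remark}\label{rem:trap}
A trap remains a trap if $\U$ or $r$ is made smaller. Its minimisers are stable. Applying Lemma~\ref{lem:conv}\eqref{conv:map} to a minimiser shows that $\ell(\cdot,V)$ is upper semicontinuous, and hence continuous, on $\U$.
\end{remark}

It is essential in the next lemma that $r'$ does not depend on the thickness of the tube.

\begin{lemma}\label{lem:trap}
Let $K$, $\gamma$, $L$ and $V$ be as in Lemma~\ref{lem:rigid}. Suppose that $\gamma$ is a closed $r$-geodesic of $K$, and let $0<\rho\le r'<r$. Then there are $\eta>0$ and an open neighbourhood $\U$ of $K$ such that
\begin{enumerate}[(i)]
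\item\label{trap:simple} if $K'\in\U$, every closed $\rho$-geodesic in $\Lambda(K',V)$ of length at most $L+\eta$ is simple;
\item\label{trap:trap} $(\U,V)$ is an $r'$-trap.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $K_j\to K$ and that $\alpha_j\in\Lambda(K_j,V)$ have unit speed and lengths $L_j$ with $\limsup L_j\le L$. Any subsequential limit of $(\alpha_j)$ belongs to $\Lambda(K,V)$ and has length at most the corresponding limit of $(L_j)$. By Lemma~\ref{lem:rigid}, after passing to a subsequence and shifting parameters,
\begin{equation}\label{eq:limit}
L_j\to L\qquad\text{and}\qquad\alpha_j\to\gamma\ \text{ locally uniformly}.
\end{equation}

If~\eqref{trap:simple} fails for all $\eta$ and $\U$, there are such $\alpha_j$ with $\alpha_j(s_j)=\alpha_j(t_j)$, where $0\le s_j\le L_j$ and $\rho\le t_j-s_j\le L_j-\rho$. By~\eqref{eq:limit} this contradicts the simplicity of $\gamma$.

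We turn to~\eqref{trap:trap}. Let $K_j\to K$. By Lemma~\ref{lem:conv}\eqref{conv:map}, $\Lambda(K_j,V)\neq\emptyset$ for large $j$ and $\limsup\ell(K_j,V)\le L$. Let $\alpha_j$ be any minimisers. It suffices to verify the required properties along a subsequence, so we may assume~\eqref{eq:limit}. Then $\alpha_j$ lies in $\Int V$ for large $j$. In view of~\eqref{trap:simple}, it remains to show that $\alpha_j$ is an $r'$-geodesic for large $j$.

Suppose not. Along a subsequence there are $t_j\to t$ and constant speed paths $\sigma_j\colon[0,r']\to\partial K_j$, of length less than $r'$, from $\alpha_j(t_j)$ to $\alpha_j(t_j+r')$. We may assume that they converge uniformly to a $1$-Lipschitz path $\sigma$ in $\partial K$. Since $d_K(\gamma(t),\gamma(t+r'))=r'$, the path $\sigma$ is a shortest path of unit speed, and it remains shortest when followed by $\gamma|_{[t+r',t+r]}$. As $\partial K$ is smooth near $\gamma$, uniqueness for the geodesic equation gives $\sigma=\gamma(t+\cdot)$.

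So, for large $j$, both $\sigma_j$ and $\alpha_j|_{[t_j,t_j+r']}$ are uniformly close to the same arc of the core of $V$. Replacing the latter by the former produces a shorter member of $\Lambda(K_j,V)$, a contradiction.
\end{proof}

We now show that every trap can be made to contain a second one, with a different minimal length.

\begin{lemma}\label{lem:split}
Let $(\U,V)$ be an $r$-trap, let $0<r'<r$, and let $J$ be an open interval containing $\ell(K,V)$ for all $K\in\U$. Then there are an $r'$-trap $(\U',V')$ with $\U'\subseteq\U$ and disjoint compact intervals $J_0,J_1\subseteq J$, as short as we wish, such that for all $K\in\U'$
\[
\Lambda(K,V')\subseteq\Lambda(K,V),\qquad\ell(K,V)\in\Int J_0,\qquad\ell(K,V')\in\Int J_1.
\]
\end{lemma}

\begin{proof}
Choose an ovaloid $K_0\in\U$ and assume $0\in\Int K_0$. Let $\gamma$ be a minimiser in $\Lambda(K_0,V)$, of length $L\in J$. It is a simple closed geodesic, hence a convex loop. It is twisted, by Synge's argument: along a periodic parallel unit field $Y\perp\gamma'$ the second variation of length would be $-\int_0^L\sec(\gamma',Y)\,dt<0$, contrary to stability.

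\emph{Step 1: increasing the curvature along $\gamma$.} Let $\Phi+1$ be the square of the Minkowski functional of $K_0$. Then $\Phi$ is $C^1$, is smooth away from $0$, and satisfies $\nabla^2\Phi\ge cI$ there for some $c>0$. Put $\kappa=|\gamma''|$ and fix $M$ such that $2M\kappa/|\nabla\Phi|>\pi^2/r^2$ along $\gamma$.

Let $\Delta=\dist(\cdot,\gamma)$. There are $\delta,B>0$ such that $\Delta^2$ is smooth on $\{\Delta<2\delta\}$ and $\nabla^2\Delta\ge-BI$ on $\{0<\Delta<2\delta\}$. Indeed, the eigenvalues of $\nabla^2\Delta$ are $0$, $1/\Delta$ and one bounded eigenvalue. Given $\eps>0$, choose a smooth function $g$ on $[0,\infty)$ which equals $Mu^2$ for $u$ near $0$, is constant on $[\delta,\infty)$, and satisfies $0\le g'\le\eps$ and $g''\ge-\eps$. (Let $g'$ rise quickly to a very small value and then decrease slowly to zero.) The function $G=g\circ\Delta$ is smooth, with
\[
0\le G\le\eps\delta\qquad\text{and}\qquad\nabla^2G\ge-(1+B)\eps I.
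\]
For small $\eps$ the sets
\[
K_s=\{\Phi+sG\le0\},\qquad s\in[0,1],
\]
therefore form a smooth family of ovaloids. They lie between $\sqrt{1-\eps\delta}\,K_0$ and $K_0$, so we may assume that they belong to $\U$.

Since $G$ and $\nabla G$ vanish on $\gamma$, the curve $\gamma$ is a closed geodesic of every $K_s$. Along $\gamma$, the Hessian $\nabla^2G$ is $2M$ times the orthogonal projection onto $(\gamma')^\perp$. By the Gauss equation, the sectional curvatures of $\partial K_1$ in planes containing $\gamma'$ exceed those of $\partial K_0$ by $2M\kappa/|\nabla\Phi|$, and so exceed $\pi^2/r^2$. By the second variation formula, as in Bonnet's theorem, $\gamma$ is not an $r$-geodesic of $K_1$. In particular it is not a minimiser in $\Lambda(K_1,V)$.

\emph{Step 2: the last moment at which $\gamma$ minimises.} By Remark~\ref{rem:trap} there is a largest $s_*$ with $\ell(K_{s_*},V)=L$, and $s_*<1$. Then $\gamma$ is an $r$-geodesic of $K_{s_*}$, while $\ell(K_s,V)<L$ for $s>s_*$. Fix $r''\in(r',r)$. We claim that $\gamma$ is an $r''$-geodesic of $K_s$ for all $s$ close to $s_*$.

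Identify the surfaces $\partial K_s$ by radial projection, which fixes $\gamma$. If the claim fails, there are $s_j\to s_*$, $t_j\to t$ and tangent vectors $w_j$ at $\gamma(t_j)$, of length less than $r''$ in $\partial K_{s_j}$, such that
\[
\exp^{s_j}_{\gamma(t_j)}(w_j)=\gamma(t_j+r'')=\exp^{s_j}_{\gamma(t_j)}(r''\gamma'(t_j)).
\]
In $\partial K_{s_*}$ the arc $\gamma|_{[t,t+r'']}$ is a proper initial part of a shortest path. It is thus the unique shortest path between its endpoints, and these are not conjugate. Uniqueness gives $w_j\to r''\gamma'(t)$. Non-conjugacy makes $(s,x,w)\mapsto(s,x,\exp^s_xw)$ injective near $(s_*,\gamma(t),r''\gamma'(t))$. Hence $w_j=r''\gamma'(t_j)$ for large $j$, a contradiction.

\emph{Step 3: flattening.} Fix $s>s_*$ as in the claim. Let $K$ be the body~\eqref{eq:flat} with $C=\lambda K_s$, where $\lambda>1$. Then $K_s\subseteq K\subseteq\lambda K_s$. For $\lambda$ close to $1$ we have $K\in\U$ and $\ell(K,V)<L$. The nearest point projection onto $K_s$ maps $\partial K$ into $\partial K_s$, fixes $\gamma$ and does not increase lengths. So $\gamma$ is an $r''$-geodesic of $K$.

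Let $V'\subseteq V$ be a thin tube with core $\gamma$. Then $\Lambda(\cdot,V')\subseteq\Lambda(\cdot,V)$. Lemmata~\ref{lem:rigid} and~\ref{lem:trap} give $\ell(K,V')=L$ and an $r'$-trap $(\U',V')$ with $K\in\U'\subseteq\U$. Take $J_0$ and $J_1$ around the distinct points $\ell(K,V)$ and $L$ of $J$, and shrink $\U'$ using Remark~\ref{rem:trap}.
\end{proof}

In the Banach--Mazur game on a topological space, Players~I and~II take turns, Player~I first, to choose the terms of a decreasing sequence of non-empty open sets. A set is residual if Player~II has a strategy which forces the intersection of the sequence into it; see~\cite[Theorem~8.33]{kechris}.

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Let $\gamma$ be the given loop and $L>A$ its length. By Lemma~\ref{lem:rigid} it is a closed $3\rho$-geodesic of $K_0$ for some $\rho>0$. Take $V$, $\eta<L-A$ and $\U$ from Lemma~\ref{lem:trap}, with $r=3\rho$ and $r'=2\rho$. Shrink $\U$ so that $|\ell(K,V)-L|<\eta$ on $\U$. The minimisers of this trap prove the first assertion.

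For the second, we play the game in $\U$. Put $r_k=(1+2^{-k})\rho$. Along with the $k$th move $\U_k$, Player~II chooses tubes $V_w$ and compact intervals $J_w$, for $w\in\{0,1\}^k$, such that
\begin{enumerate}[(A)]
\item\label{g:trap} $(\U_k,V_w)$ is an $r_k$-trap;
\item\label{g:len} $\Lambda(K,V_w)\subseteq\Lambda(K,V)$ and $\ell(K,V_w)\in\Int J_w$ for all $K\in\U_k$;
\item\label{g:int} if $k\ge1$ and $w\in\{0,1\}^{k-1}$, then $J_{w0}$ and $J_{w1}$ are disjoint subintervals of $J_w$ of length at most $2^{-k}$.
\end{enumerate}
We start with $\U_0=\U$, $V_\emptyset=V$ and $J_\emptyset=[L-\eta,L+\eta]$. Suppose that Player~I has chosen an open subset of $\U_k$. Beginning with this set, Player~II applies Lemma~\ref{lem:split} to each $V_w$, $w\in\{0,1\}^k$, in turn, with $r=r_k$, $r'=r_{k+1}$ and $J=\Int J_w$. Each application shrinks the current open set and provides $V_{w0}=V_w$, $V_{w1}=V'$, $J_{w0}$ and $J_{w1}$. The final open set is the reply $\U_{k+1}$. Conditions~\eqref{g:trap}--\eqref{g:int} then hold for $k+1$.

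Let $K\in\bigcap_k\U_k$. By~\eqref{g:int}, the set $\bigcap_k\bigcup_{w\in\{0,1\}^k}J_w$ is a Cantor set in $[L-\eta,L+\eta]$. Let $l$ be one of its points. By~\eqref{g:trap} and~\eqref{g:len}, there are closed $\rho$-geodesics in $\Lambda(K,V)$ whose lengths tend to $l$. Lemma~\ref{lem:conv}\eqref{conv:geo} yields a closed $\rho$-geodesic in $\Lambda(K,V)$ of length $l$, and it is simple by Lemma~\ref{lem:trap}\eqref{trap:simple}. Hence the strategy is winning.
\end{proof}

\section{Detection of twisted loops in odd dimensions}\label{sec:detect}

Here we prove Theorem~\ref{thm:detect}. Starting from a closed geodesic of an ovaloid, we make it first simple, then long and finally twisted. Spaces of smooth closed curves with a given period carry the $C^\infty$ topology.

\begin{lemma}\label{lem:open}
Let $\gamma$ be a smooth regular closed curve with $\gamma''_\perp$ nowhere zero. There is $\eta>0$ such that every curve close enough to $\gamma$ satisfies the inequality in~\eqref{eq:loop} whenever $0<|s-t|\le\eta$. Consequently, the convex loops form an open set.
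\end{lemma}

\begin{proof}
For any smooth regular curve $\beta$, Taylor's formula gives
\[
\sk{\beta(s)-\beta(t)}{\beta''_\perp(t)}=\int_t^s(s-u)\sk{\beta''(u)}{\beta''_\perp(t)}\,du.
\]
If $\beta$ is close to $\gamma$ and $u$ is close to $t$, the inner product on the right is close to $|\gamma''_\perp(t)|^2>0$. This proves the first assertion. The second follows, since the remaining pairs $(s,t)$ lie in a compact set disjoint from the diagonal.
\end{proof}

\begin{remark}\label{rem:finite}
A prime closed geodesic $\gamma$ of an ovaloid has only finitely many pairs of distinct $s,t\in\R/L\Z$ with $\gamma(s)=\gamma(t)$. Indeed, for such a pair $\gamma'(s)=\gamma'(t)$ would contradict primality, and $\gamma'(s)=-\gamma'(t)$ would give $\gamma(s+u)=\gamma(t-u)$ for all $u$, and hence $\gamma'(\frac{s+t}2)=0$. So the two velocities are independent and the pair is isolated. Such pairs also stay away from the diagonal.
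\end{remark}

\begin{lemma}\label{lem:simple}
If $n\ge3$, every prime closed geodesic $\gamma$ of an ovaloid $K$ is a limit of convex loops.
\end{lemma}

\begin{proof}
Let $\tau_1,\dots,\tau_m$ be the parameters which occur in the pairs of Remark~\ref{rem:finite}, and surround them by disjoint closed intervals $I_1,\dots,I_m$. The unit tangent vectors of $\partial K$ whose geodesics meet a given smooth curve form a smooth image of a manifold of dimension $n+1$. As $n+1<2n-1$, this is a null subset of the unit tangent bundle. We may therefore choose successively geodesic arcs $\sigma_i\colon I_i\to\partial K$, arbitrarily close to $\gamma|_{I_i}$, with pairwise disjoint images. Using fixed cut-off functions, we obtain closed curves $\beta_j\to\gamma$ in $\partial K$ which, on fixed neighbourhoods of $\tau_1,\dots,\tau_m$, are pairwise disjoint geodesic arcs.

Suppose that infinitely many $\beta_j$ violate~\eqref{eq:loop}, at pairs $(s_j,t_j)$. By Lemma~\ref{lem:open}, a subsequence of these pairs converges to $(s,t)$ with $s\ne t$ and $\sk{\gamma(s)-\gamma(t)}{\gamma''(t)}\le0$. Since $K$ is strictly convex and $\gamma''(t)$ is an inner normal, $\gamma(s)=\gamma(t)$. So $s$ and $t$ are two of the $\tau_i$. For large $j$ in the subsequence, $(\beta_j)''_\perp(t_j)$ is then also an inner normal of $K$, and strict convexity gives $\beta_j(s_j)=\beta_j(t_j)$. This contradicts the disjointness of the arcs.
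\end{proof}

\begin{lemma}\label{lem:long}
If $n\ge3$ and $k\ge2$, the $k$-fold cover of a convex loop $\gamma$ is a limit of convex loops.
\end{lemma}

\begin{proof}
Let $\gamma$ have unit speed and length $L$, and put $\kappa=|\gamma''|$. The bundle $\{\gamma',N\}^\perp$ over the circle is orientable of rank $n-1\ge2$, so it has smooth $L$-periodic orthonormal sections $E_1,E_2$. For $m\in\N$ and $\delta>0$ put
\[
\omega=\tfrac{2\pi}L\bigl(m+\tfrac1k\bigr),\qquad Y(t)=\cos(\omega t)E_1(t)+\sin(\omega t)E_2(t),\qquad\beta=\gamma+\delta Y.
\]
The curve $\beta$ has period $kL$. We must show that
\[
f=\sk{\beta(t+jL+h)-\beta(t)}{\beta''_\perp(t)}
\]
is positive for $0\le j<k$ and $|h|\le L/2$, unless $j=h=0$.

Let $j\neq0$ and $Z(t)=Y(t+jL)-Y(t)$, so that $\beta(t+jL+h)=\beta(t+h)+\delta Z(t+h)$. We have $Z\perp\gamma',\gamma''$, and $\beta''_\perp=\gamma''+\delta(Y''+c\gamma')+O(\delta^2)$ for a scalar function $c$. Hence, for fixed $m$ and uniformly in $t$,
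\[
f=\tfrac12\kappa^2h^2+\sk{Z'}{\gamma''}h\delta+\sk{Z}{Y''}\delta^2+O\bigl((|h|+\delta)^3\bigr).
\]
The coefficient $\sk{Z'}{\gamma''}=-\sk{Z}{\gamma'''}$ is bounded independently of $m$, whereas
\[
\sk{Z}{Y''}=\omega^2\bigl(1-\cos\tfrac{2\pi j}k\bigr)+O(\omega)\qquad\text{as }m\to\infty.
\]
Fix $m$ so large that the quadratic part of $f$ is positive definite in $(h,\delta)$ for all $t$ and all $j\neq0$. Then there is $\eta>0$ such that $f>0$ when $j\ne0$, $|h|\le\eta$ and $\delta$ is small. After decreasing $\eta$, Lemma~\ref{lem:open} covers the case $j=0$, $0<|h|\le\eta$. For $\eta\le|h|\le L/2$ and small $\delta$, positivity follows from~\eqref{eq:loop} for $\gamma$.
\end{proof}

The following variation formula will be used in both parities. A dot denotes the derivative with respect to $\eps$ at $\eps=0$.

\begin{lemma}\label{lem:var}
Let $N_\eps\colon\R/L\Z\to\Sph^n$ be continuous curves which are smooth in $(\eps,t)$ on each closed interval of a fixed finite partition. Suppose that their holonomies $H_\eps$ have fixed spaces of constant dimension for $\eps$ near $0$. Then all periodic parallel fields $Y,Z$ along $N=N_0$ satisfy
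\begin{equation}\label{eq:var}
\int_0^L\Bigl(\sk{\dot N}{Y}\sk{N'}{Z}-\sk{N'}{Y}\sk{\dot N}{Z}\Bigr)\,dt=0.
\end{equation}
\end{lemma}

\begin{proof}
Since $H_\eps-I$ has constant rank, there are $z_\eps\in\Fix H_\eps$ with $z_\eps\to Z(0)$. As $H_\eps$ is orthogonal, $\sk{(H_\eps-I)Y(0)}{z_\eps}=0$. Dividing by $\eps$ and letting $\eps\to0$ gives $\sk{\dot HY(0)}{Z(0)}=0$. By~\eqref{eq:transport} we have $\dot H=H\int_0^LU^{-1}\dot\Omega U\,dt$, and so $\int_0^L\sk{\dot\Omega Y}{Z}\,dt=0$. Because $Y,Z\perp N$, this integrand equals that of~\eqref{eq:var}.
\end{proof}

\begin{lemma}\label{lem:twist}
If $n$ is odd, every convex loop is a limit of twisted convex loops.
\end{lemma}

\begin{proof}
In the open set of convex loops, those which lie in no affine hyperplane form a dense open set. The function $\dim\Fix H$ is upper semicontinuous with finitely many values, so it is locally constant on a dense open set. We show that any $\gamma$ belonging to both sets is twisted. We may assume that it has unit speed, and put $\kappa=|\gamma''|$.

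If $\gamma$ is not twisted, then $\dim\Fix H\ge4$ by~\eqref{eq:parity}. So there are orthonormal periodic parallel fields $Y,Z\perp\gamma'$. Write $y=\sk{N'}{Y}$ and $z=\sk{N'}{Z}$. For a smooth periodic function $\varphi$, let $N_\eps$ be the normal of the convex loop $\gamma+\eps\varphi Y$. Modulo $\Span\{\gamma',N\}$ we have, by~\eqref{eq:parallel},
\[
-\kappa\dot N\equiv(\varphi Y)''\equiv\varphi''Y-\varphi yN'.
\]
Hence $-\kappa\sk{\dot N}{Y}=\varphi''-\varphi y^2$ and $-\kappa\sk{\dot N}{Z}=-\varphi yz$, and~\eqref{eq:var} becomes
\[
\int_0^L\varphi''\,\frac z\kappa\,dt=0.
\]
Since $\varphi$ is arbitrary, the periodic function $z/\kappa$ is constant. By symmetry, so is $y/\kappa$. Therefore some non-zero linear combination $W$ of $Y$ and $Z$, with constant coefficients, satisfies $\sk{N'}{W}=0$ everywhere. By~\eqref{eq:parallel}, $W$ is a constant vector. As $\gamma'\perp W$, the loop lies in a hyperplane, a contradiction.
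\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
It suffices to approximate an ovaloid $K$, and we may assume $0\in\Int K$. Every compact Riemannian manifold without boundary has a non-constant closed geodesic~\cite{LF}, so $K$ has a prime one. Let $\gamma$ be a multiple cover of it of length greater than $A$. By Lemmata~\ref{lem:simple}, \ref{lem:long} and~\ref{lem:twist}, there are twisted convex loops $\gamma_j\to\gamma$. Their lengths eventually exceed $A$, and their normals $N_j$ converge uniformly to the outer normal $N$ of $K$ along $\gamma$.

Choose $\lambda_j\to1$ such that $\gamma_j$ lies in $\Int(\lambda_jK)$, and let $K_j$ be the body~\eqref{eq:flat} determined by $\gamma_j$ and $C=\lambda_jK$. For $\mu\in(0,1)$, $x\in K$ and all $t$,
\[
\sk{\mu x-\gamma(t)}{N(t)}\le-(1-\mu)\min\sk{\gamma}{N}<0.
\]
Hence $\mu K\subseteq K_j\subseteq\lambda_jK$ for large $j$, and so $K_j\to K$.
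\end{proof}

\section{Typical non-existence in even dimensions}\label{sec:even}

We now prove Theorem~\ref{thm:even}. We show that a closed geodesic of a generic polytope must return to every facet it visits, and that this is impossible close to a prime geodesic of an ovaloid.

\paragraph{Notation.} The faces of dimension $n$ and $n-1$ of a polytope $P\in\K$ are its \emph{facets} and \emph{ridges}. For unit vectors $a\ne\pm b$, let $R(a,b)$ be the rotation which takes $a$ to $b$ and fixes $\{a,b\}^\perp$ pointwise. It is the transport~\eqref{eq:transport} along the shorter great circle arc from $a$ to $b$.

\medskip
The first lemma is folklore and holds for all $n\ge2$.

\begin{lemma}\label{lem:poly}
A closed geodesic $\gamma$ of a polytope $P$ meets no face of dimension at most $n-2$. It is a polygon, and it crosses a ridge transversally whenever it meets one. On passing from a facet with outer unit normal $a$ to one with outer unit normal $b$, its velocity changes from $v$ to $R(a,b)v$, where $\sk vb>0$.
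\end{lemma}

\begin{proof}
Let $p$ be a point of $\gamma$, lying in the relative interior of a face $F$. Every point of $\partial P$ near $p$ is joined to $p$ by a segment in $\partial P$. So $\gamma$ consists locally of two segments issuing from $p$, in unit directions $x$ and $y$.

Suppose that $\dim F\le n-2$. Near $p$, the polytope coincides with $p+(E\times C)$, where $E$ is the linear space parallel to $F$ and $C\subseteq E^\perp$ is a pointed polyhedral cone of dimension at least $3$. Write $x=(x_1,x_2)$ and $y=(y_1,y_2)$ accordingly. If exactly one of $x_2,y_2$ vanishes, the two segments lie in a common facet and form a corner, which is impossible.

If neither vanishes, cut $C$ by a three-dimensional subspace containing $x_2$, $y_2$ and an interior point of $C$. The boundary of the resulting pointed cone lies in $\partial C$ and has total angle less than $2\pi$. It therefore contains a path from $x_2$ to $y_2$ of length $l<|x_2|+|y_2|$. This gives a path from $x$ to $y$ in $E\times\partial C$ of length
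\[
\sqrt{|x_1-y_1|^2+l^2}<\sqrt{(|x_1|+|y_1|)^2+(|x_2|+|y_2|)^2}\le|x|+|y|.
\]
After scaling, this shortens arbitrarily small arcs of $\gamma$, which is again impossible.

Thus $x_2=y_2=0$, and locally $\gamma$ runs straight inside $F$; in particular $F$ is not a vertex. Follow $\gamma$ until it first reaches a proper face of $F$. The same argument shows that it was in that face slightly earlier, a contradiction.

If $F$ is a ridge, then $\gamma$ becomes straight when the two adjacent facets are unfolded into one hyperplane. It cannot run inside $F$, since it would reach a smaller face. So it crosses $F$ transversally, and the remaining assertions follow.
\end{proof}

The cyclic sequence of facets traversed by $\gamma$ in one period is its \emph{itinerary}.

Consider configurations $(a_1,\dots,a_m)\in(\Sph^n)^m$ with $a_i\ne\pm a_j$ for $i\neq j$. Each cyclic word in the letters $1,\dots,m$, with consecutive letters distinct, determines a closed spherical polygon and hence a holonomy $H$. For each word, $\dim\Fix H$ is an upper semicontinuous function of the configuration, so it is locally constant on a dense open set. Call a configuration \emph{generic} if all of these countably many functions are locally constant at it. By the Baire category theorem, generic configurations are dense. Call a polytope \emph{generic} if its outer unit facet normals belong to a generic configuration. Tilting the facets of an arbitrary polytope shows that generic polytopes are dense in $\K$.

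\begin{lemma}\label{lem:once}
Let $n$ be even and let $P$ be a generic polytope. Then no facet occurs exactly once in the itinerary of a closed geodesic of $P$.
\end{lemma}

\begin{proof}
Suppose that the facet with normal $a$ occurs exactly once. Let $N$ be the spherical polygon through the normals of the itinerary, with $N(0)=a$. By Lemma~\ref{lem:poly}, the successive velocities of the geodesic are the values at the vertices of $N$ of a periodic parallel unit field $Y$, and $\sk{Y}{N'}>0$ on every side. Thus $\Fix H$ contains $a$ and $Y(0)$. By~\eqref{eq:parity} its dimension is odd, so there is a periodic parallel unit field $Z\perp Y$.

Replace $a$ by $a_\eps=a\cos\eps+Z(0)\sin\eps$ and keep the other normals. Only the two sides of $N$ adjacent to $N(0)$ move. If such a side has other endpoint $b$, parameterise it as
\[
N_\eps=\frac{q_\eps}{|q_\eps|},\qquad q_\eps=\theta a_\eps+(1-\theta)b,
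\]
where $\theta\in[0,1]$ is an affine function of $t$. Since $P$ is generic, Lemma~\ref{lem:var} applies.

On either of the two sides put $u=N'/|N'|$. The parallel fields have the form $Y=yu+Y_0$ and $Z=zu+Z_0$, with constant scalars $y>0$ and $z$ and constant vectors $Y_0,Z_0\in\{a,b\}^\perp$. Orthonormality gives $\sk{Y_0}{Z_0}=-yz$ and $|Z_0|^2=1-z^2$. Moreover $\dot N=cu+fZ_0$, where $f=\theta/|q_0|$ and $c$ is a scalar function. The integrand of~\eqref{eq:var} is therefore
\[
|N'|\,f\,\bigl(z\sk{Z_0}{Y_0}-y|Z_0|^2\bigr)=-|N'|\,f\,y.
\]
It is negative in the interior of these two sides, and it vanishes on all the others. This contradicts~\eqref{eq:var}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Let $\G(r,A)$ be the set of bodies which have a closed $r$-geodesic of length at most $A$. It is closed by Lemma~\ref{lem:conv}\eqref{conv:geo}. Every body with a closed geodesic belongs to $\G(r,2^kr)$ for some rational $r>0$ and some $k\in\N$. Since $\G(r,r)=\emptyset$, it suffices to show that if $\G(r,A)$ is nowhere dense, then so is $\G(r,2A)$.

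Suppose instead that $\G(r,2A)$ has non-empty interior. Choose an ovaloid $K\notin\G(r,A)$ in this interior, and generic polytopes $P_j\in\G(r,2A)$ with $P_j\to K$. Let $\gamma_j$ be a closed $r$-geodesic of $P_j$ of length $L_j\le2A$. By Lemma~\ref{lem:conv}\eqref{conv:geo} we may assume that $L_j\to L$ and that $\gamma_j$ converges to a closed $r$-geodesic $\gamma$ of $K$ of length $L$. This geodesic is prime, since otherwise its least period would be at most $A$. By Remark~\ref{rem:finite}, after shifting the parameter, we may assume that $\gamma(t)=\gamma(0)$ only for $t\in L\Z$.

Let $F_j$ be a facet of $P_j$ containing $\gamma_j(0)$. Every subsequential Hausdorff limit of $(F_j)$ is a convex subset of $\partial K$ containing $\gamma(0)$. As $K$ is strictly convex, $F_j\to\{\gamma(0)\}$. Consequently the sets
\[
T_j=\{t\in[-L_j/2,L_j/2]\colon\gamma_j(t)\in F_j\}
\]
converge to $\{0\}$. Fix $j$ with $T_j\subseteq(-r/2,r/2)$. If $s<t$ belong to $T_j$, then $\gamma_j|_{[s,t]}$ is a shortest path between two points of the convex set $F_j\subseteq\partial P_j$. It is thus the segment joining them, and $[s,t]\subseteq T_j$. So $T_j$ is an interval. By Lemma~\ref{lem:poly}, $F_j$ occurs exactly once in the itinerary of $\gamma_j$, contrary to Lemma~\ref{lem:once}.
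\end{proof}

\section{Comparison with polytopes}

In Section~\ref{sec:even}, typical bodies inherited their behaviour from polytopes. Theorem~\ref{thm:odd}\eqref{odd:b} is different, since no polytope has the property asserted there. Polytopes do, however, limit the size of the Cantor sets which occur. Let $S(K)$ denote the set of lengths of all closed geodesics of $K$.

\begin{prp}
Let $n\ge2$. The set $S(P)$ is countable for every polytope $P\in\K$, and $S(K)$ has Hausdorff dimension zero for a typical $K\in\K$.
\end{prp}

\begin{proof}
Unfolding the facets of an itinerary determines an isometry $g$ of $\R^n$. A closed geodesic with this itinerary unfolds to a line which $g$ translates along itself by the length of the geodesic. This length equals $\lim_{k\to\infty}|g^k(0)|/k$, so it depends only on the itinerary. Hence $S(P)$ is countable.

For $m\in\N$, let $S_m(K)$ be the set of lengths, not exceeding $m$, of closed $\frac1m$-geodesics of $K$. These sets increase to $S(K)$. By Lemma~\ref{lem:conv}\eqref{conv:geo}, $S_m(K)$ is compact, and any open set containing it contains $S_m(K')$ for all $K'$ near $K$. The bodies for which $S_m(K)$ is covered by finitely many open intervals $J_i$ with $\sum_i|J_i|^{1/m}<1/m$ therefore form an open set. This set contains all polytopes, so it is dense. If $K$ belongs to all of these sets, then each $S_m(K)$, and hence $S(K)$, has Hausdorff dimension zero.
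\end{proof}

\begin{remark}
For odd $n\ge3$, our arguments do not decide whether the closed geodesics of a typical convex surface have dense union, nor whether every convex surface has a closed geodesic.
\end{remark}

\begin{thebibliography}{99}

\bibitem{anosov} D.~V. Anosov. On generic properties of closed geodesics. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 46:675--709, 1982.

\bibitem{birkhoff} G.~D. Birkhoff. \emph{Dynamical Systems}. American Mathematical Society, 1927.

\bibitem{cheng} H.~Y. Cheng. Stable closed geodesics and stable figure-eights in convex hypersurfaces. arXiv preprint, 2022.

\bibitem{docarmo} M.~P. do~Carmo. \emph{Riemannian Geometry}. Birkh\"auser, 1992.

\bibitem{DM} M.~Dymond and O.~Maleva. A dichotomy of sets via typical differentiability. \emph{Forum Math. Sigma}, 8:e41, 2020. arXiv:1909.03487.

\bibitem{gruber88} P.~M. Gruber. Geodesics on typical convex surfaces. \emph{Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Natur.}, 82:651--659, 1988.

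\bibitem{gruber91} P.~M. Gruber. A typical convex surface contains no closed geodesic! \emph{J. Reine Angew. Math.}, 416:195--205, 1991.

\bibitem{KLP} V.~Kapovitch, A.~Lytchak and A.~Petrunin. Metric-measure boundary and geodesic flow on Alexandrov spaces. \emph{J. Eur. Math. Soc.}, 23:29--62, 2021.

\bibitem{kechris} A.~S. Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{klee} V.~Klee. Some new results on smoothness and rotundity in normed linear spaces. \emph{Math. Ann.}, 139:51--63, 1959.

\bibitem{LF} L.~A. Lyusternik and A.~I. Fet. Variational problems on closed manifolds. \emph{Dokl. Akad. Nauk SSSR}, 81:17--18, 1951.

\bibitem{PT} D.~Preiss and J.~Ti\v ser. Points of non-differentiability of typical Lipschitz functions. \emph{Real Anal. Exchange}, 20:219--226, 1994/95.

\bibitem{RV} J.~Rouyer and C.~V\^ilcu. Simple closed geodesics on most Alexandrov surfaces. \emph{Adv. Math.}, 278:103--120, 2015.

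\bibitem{schneider} R.~Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}. Cambridge University Press, second edition, 2014.

\bibitem{synge} J.~L. Synge. On the connectivity of spaces of positive curvature. \emph{Quart. J. Math.}, 7:316--320, 1936.

\bibitem{zam82} T.~Zamfirescu. Many endpoints and few interior points of geodesics. \emph{Invent. Math.}, 69:253--257, 1982.

\bibitem{zam92} T.~Zamfirescu. Long geodesics on convex surfaces. \emph{Math. Ann.}, 293:109--114, 1992.

\end{thebibliography}
\end{document}
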